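\documentclass[12pt,onecolumn,journal]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{A duality-based approach to the\\ground energy of quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we study how accurately the ground energy of a quantum spin chain can be certified by eigenvalue problems on windows of $n$ sites. Each window keeps a local copy of the quantum state, and the constraints that make neighboring copies agree are dualized. This gives the dual of the standard marginal relaxation, whose error per site is known to be $O(1/n)$ and is observed to be close to $n^{-2}$ on critical chains. We prove that the error is $O(\log^2 n/n^2)$ for every chain with bounded nearest-neighbor interactions and fixed local dimension. No spectral gap, area law or translation invariance is assumed. The exponent $2$ is optimal. As a consequence, the ground energy per site of an arbitrary chain can be computed to accuracy $\varepsilon$ in deterministic classical time $2^{O(\varepsilon^{-1/2}\log(1/\varepsilon))}$ per site, in place of $2^{O(1/\varepsilon)}$. Moreover, a matrix product state with bond dimension of the same order attains this accuracy. The analysis rests on a new inequality: closing a wire of length $\ell$ into a ring, through an arbitrary junction, lowers its ground energy by at most $O(\log^2\ell/\ell)$.
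\end{abstract}

\section{Introduction}

Computing the smallest eigenvalue of a sum of local Hermitian operators is a basic problem in many-body physics and in complexity theory. Variational methods bound this eigenvalue from above. To certify their accuracy one also needs lower bounds, and these are usually obtained by decomposing the system into small pieces.

The oldest bound of this kind is due to Anderson~\cite{anderson}, who adds up the ground energies of clusters of $n$ sites. Its error per site is $O(1/n)$. A stronger bound is obtained by minimizing the energy over density matrices on windows of $n$ sites that agree on their overlaps. This \emph{marginal relaxation} and its variants are studied, e.g., in~\cite{barthel,baumgratz,kull}. For translation-invariant chains it is called the locally translation-invariant (LTI) hierarchy. In~\cite{eisert} it is shown that relaxations of this type have error $O(1/n)$, as Anderson's bound does. The computations in~\cite{kull} show a much faster decay, close to $n^{-2}$, on critical chains. To our knowledge, no guarantee better than $O(1/n)$ was available for general chains, and the worst-case exponent was open. The rates recently obtained in~\cite{almasi} concern a different, sum-of-squares hierarchy for general qubit Hamiltonians.

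A related question is the cost of approximating the ground energy per site to accuracy $\varepsilon$. At inverse-polynomial accuracy the problem is QMA-hard already on a line~\cite{agik}. Efficient algorithms exist under a spectral gap~\cite{lvv}, and subexponential ones under an area law~\cite{huang}. Without such assumptions, the best bound we know is $2^{O(1/\varepsilon)}$, obtained by cutting the chain into pieces of length $1/\varepsilon$. In~\cite{kaa} thermal states at inverse temperature $\beta$ are approximated by matrix product operators of bond dimension $\exp(\tilde O(\beta^{2/3}))$. However, the algorithm given there takes time exponential in $\beta$, and accuracy $\varepsilon$ in the energy calls for $\beta$ of order $1/\varepsilon$ in general.

Our starting point is the scheme proposed by Notarnicola, Franceschelli and Notarstefano~\cite{nfn} for distributed min-max optimization. They pass to a dual problem over the simplex, give each agent a copy of the dual variable, and dualize the constraints that make the copies agree. The new multipliers act as transfers between neighbors and cancel in the sum. Hence the local optimal values add up to a valid bound at every iteration. An extreme eigenvalue has the same structure, with density matrices in place of the simplex. The difference is that an agent can only store a marginal of the dual variable, so the decomposition is no longer exact. The resulting relaxation and its dual are those of~\cite{kull}. What is new here is the bound on the loss.

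The analysis borrows several tools. The observation that a low-degree monomial crosses some bond of a long wire only a few times, and its combination with Chebyshev polynomials and energy truncation, come from the area law of Arad, Kitaev, Landau and Vazirani~\cite{aklv}. Chebyshev expansions of imaginary-time evolution are used in~\cite{kaa}. We also use the Lieb--Robinson bound~\cite{lr}, in the factorized form of~\cite{osborne}. The passage from real to imaginary time by the maximum principle is in the spirit of~\cite{sbt}.

We make three contributions. First, as the main result, we prove that the marginal relaxation has error $O(\log^2 n/n^2)$ per site on every chain (Theorem~\ref{thm:main} and Corollary~\ref{cor:lti}). An exactly solvable chain has error $\Omega(1/n^2)$, so the worst-case exponent is exactly $2$. The key step is that an optimal transfer across an overlap of $\ell$ sites loses only $O(\log^2\ell/\ell)$ in energy, whatever lies on the two sides. Second, we obtain a classical algorithm for the ground energy per site of arbitrary chains that is subexponential in $1/\varepsilon$ (Corollary~\ref{cor:alg}). Third, we recover a primal solution, namely a matrix product state with the same accuracy (Theorem~\ref{thm:primal}).

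Section~\ref{sec:setup} describes the problem and the decomposition. Section~\ref{sec:analysis} contains the analysis, and Section~\ref{sec:example} shows that the exponent cannot be improved. The standard facts that we use are stated in the Appendix.

\section{Problem Set-up and Duality-Based Algorithm}
\label{sec:setup}

In this section we define the problem and the local eigenvalue problems that replace it.

\subsection{Spin chain set-up}

All Hilbert spaces are finite-dimensional. We write $\|\cdot\|$ for the operator norm and $E(G)$ for the smallest eigenvalue of a Hermitian operator $G$. Identity factors are omitted, and logarithms are natural. A \emph{state} is a density matrix, and $\mu_B$ is the marginal of the state $\mu$ on the subsystem $B$.

We consider $M$ sites of dimension $d\ge2$ and the Hamiltonian
\[
H=\sum_{j=1}^{M-1}h_j,\qquad \|h_j\|\le1,
\]
where $h_j$ is Hermitian and acts on sites $j$ and $j+1$. The ground energy is
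\begin{equation}
E^\star=\max\{P : P\preceq H\}=\min_{\mu\text{ state}}\tr(H\mu).
\label{eq:ground}
\end{equation}
The first expression is an epigraph problem, and $\mu$ is its multiplier.

Fix $\ell\ge2$. After appending noninteracting sites, we may split the chain into blocks $B_0,\dots,B_N$ of $\ell$ sites, with $N\ge1$ and $N-1\le M/\ell$. Let $D^i$ be the sum of the bonds inside $B_i$, and let $v^i$ be the bond joining $B_{i-1}$ to $B_i$. Agent $i\in\{1,\dots,N\}$ owns the window $B_{i-1}B_i$ and the operator
\[
H^1=D^0+v^1+D^1,\qquad H^i=v^i+D^i\quad(i\ge2),
\]
so that $H=\sum_iH^i$. Giving each agent a local copy of the multiplier in~\eqref{eq:ground}, we obtain the marginal relaxation
\begin{equation}
\begin{split}
E_\ell=\min\ &\sum_{i=1}^N\tr(H^i\mu^i)\\
\text{subj. to }\ &\mu^i\text{ is a state on }B_{i-1}B_i,\quad i=1,\dots,N,\\
&\mu^i_{B_i}=\mu^{i+1}_{B_i},\quad i=1,\dots,N-1.
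\end{split}
\label{eq:copies}
\end{equation}
For diagonal Hamiltonians this relaxation is exact, because consistent distributions on a path extend to a Markov chain. Consistent quantum marginals need not have any common extension.

If all the bonds equal one operator $h$, we set $e_\infty=\lim_{M\to\infty}E^\star/M$. Level $n$ of the LTI hierarchy is
\begin{equation}
e_n=\min\{\tr(h\,\mu_{1,2}) : \mu\text{ is a state on $n$ sites},\ \mu_{1,\dots,n-1}=\mu_{2,\dots,n}\}.
\label{eq:lti}
\end{equation}

\subsection{Duality-Based Energy Certification (DBEC)}

We attach a Hermitian multiplier $\lambda^i$, acting on $B_i$, to the $i$-th agreement constraint in~\eqref{eq:copies}, and set $\lambda^0=\lambda^N=0$. We call these operators \emph{transfers}. The dual problem is
\begin{equation}
\max_{\lambda^1,\dots,\lambda^{N-1}}\ \sum_{i=1}^N\rho^i,\qquad
\rho^i=E(H^i+\lambda^i-\lambda^{i-1}).
\label{eq:dual}
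\end{equation}
The analogue of the iteration in~\cite{nfn} is given below. The step-sizes $\gamma(t)>0$ satisfy $\sum_t\gamma(t)=\infty$ and $\sum_t\gamma(t)^2<\infty$.

\medskip
\noindent\fbox{\parbox{0.96\linewidth}{
\textbf{Algorithm DBEC} (agent $i$, iteration $t$)

\textbf{Receive} $\lambda^{i-1}(t)$ from agent $i-1$.

\textbf{Compute} the smallest eigenvalue $\rho^i(t)$ and a ground state $\mu^i(t)$ of $H^i+\lambda^i(t)-\lambda^{i-1}(t)$.

\textbf{Receive} $\mu^{i+1}_{B_i}(t)$ from agent $i+1$, if $i<N$.

\textbf{Update}, if $i<N$, $\ \lambda^i(t+1)=\lambda^i(t)+\gamma(t)\big(\mu^i_{B_i}(t)-\mu^{i+1}_{B_i}(t)\big)$.
}}
\medskip

We will show that each overlap costs at most
\begin{equation}
\delta_\ell=\frac{50\,d^2L+80L^2}{\ell},\qquad L=\log(e\ell d^2).
\label{eq:delta}
\end{equation}
We have not optimized the constants.

\section{Algorithm Analysis}
\label{sec:analysis}

The analysis proceeds through a sequence of reformulations. Two local copies that agree on an overlap have a common purification. In this purification the two outer systems act on the same space, so the chain is closed into a ring. We therefore compare the ground energies of a chain and of its closure. The comparison follows from bounds on the closed time evolution, for complex and for real times.

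We begin with the relation between the two problems of Section~\ref{sec:setup}.

\begin{lemma}
\label{lem:duality}
Problem~\eqref{eq:dual} has an optimal solution, and its value is $E_\ell\le E^\star$. The iterates of DBEC satisfy $\sum_i\rho^i(t)\le E^\star$ for all $t$, and $\sum_i\rho^i(t)\to E_\ell$. This holds for arbitrary Hermitian $H^i$ on $B_{i-1}B_i$ and for blocks of arbitrary dimensions.
\end{lemma}
\begin{IEEEproof}
The Lagrangian of~\eqref{eq:copies} is $\sum_i\tr((H^i+\lambda^i-\lambda^{i-1})\mu^i)$, and its minimum over states is $\sum_i\rho^i$. The maximally mixed states are feasible and positive definite. By (A2) there is no duality gap and the dual optimum is attained. Summing the inequalities $H^i+\lambda^i-\lambda^{i-1}\succeq\rho^i$ cancels the transfers and gives $E^\star\ge\sum_i\rho^i$. Finally, the differences $\mu^i_{B_i}-\mu^{i+1}_{B_i}$ form a bounded supergradient of the dual function, so (A3) applies.
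\end{IEEEproof}

Next, we introduce the closure.

\begin{definition}
\label{def:wire}
Let $B$ consist of $\ell\ge2$ sites of dimension $d$, and let $J$, $J'$ be two further systems. A \emph{wire Hamiltonian} on $J\otimes B\otimes J'$ is a sum of Hermitian operators
\[
K=X+v+D+v'+Y,\qquad D=\sum_{j=1}^{\ell-1}h_j.
\]
Here $X$ acts on $J$, $v$ on $J$ and site $1$, $h_j$ on sites $j,j+1$, $v'$ on site $\ell$ and $J'$, and $Y$ on $J'$. The terms $v$, $h_j$, $v'$ have norm at most $1$, while $X$ and $Y$ are arbitrary.

When $J'$ is a copy of $J$, the \emph{closure} is the linear map from operators on $J\otimes B\otimes J'$ to operators on $J\otimes B$ defined by
\[
\Gamma(x\otimes b\otimes y)=xy\otimes b.
\]
\end{definition}

Thus $\Gamma(K)$ is the Hermitian operator in which both ends of the wire are attached to $J$. Up to and including Proposition~\ref{prop:ring}, $K$ is a wire Hamiltonian and $J'$ is a copy of $J$.

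\emph{Cut $j$} separates $J$ and sites $1,\dots,j$ from the remaining sites and $J'$. If $G=G_L\otimes G_R$ across a cut, then $\Gamma(G)=G_LG_R$, with both factors regarded as operators on $J\otimes B$. Hence
\begin{equation}
\|\Gamma(G)\|\le\|G\|_\pi:=\inf\Big\{\sum_a\|G_L^a\|\,\|G_R^a\| : G=\sum_aG_L^a\otimes G_R^a\Big\}.
\label{eq:proj}
\end{equation}
For a fixed cut the norm $\|\cdot\|_\pi$ is submultiplicative. Expanding $G$ in the matrix units of $J'$ also gives
\begin{equation}
\|\Gamma(G)\|\le(\dim J)^2\|G\|,
\label{eq:crude}
\end{equation}
whatever the middle factor $B$ is.

The next lemma is the central estimate. It replaces the dimension factor in~\eqref{eq:crude} by one that is only polynomial when $G$ is a polynomial in $K$ of degree $O(\ell)$. We set
\[
r=\ell-1,\qquad \kappa=\frac{\log(erd^2)}{r}.
\]

\begin{lemma}
\label{lem:poly}
For every complex polynomial $p$ of degree at most $m$,
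\[
\|\Gamma(p(K))\|\le(m+1)\,e^{\kappa m}\,\|p(K)\|.
\]
\end{lemma}
\begin{IEEEproof}
Write $G=p(K)=\sum_\alpha x_\alpha\otimes b_\alpha\otimes y_\alpha$.

\emph{Step 1: longer rings.} For $s\ge1$ define on $(J\otimes B)^{\otimes s}$
\[
G^{[s]}=\sum_{\alpha_1,\dots,\alpha_s}\ \bigotimes_{k=1}^s\big(x_{\alpha_k}y_{\alpha_{k-1}}\otimes b_{\alpha_k}\big),\qquad\alpha_0:=\alpha_s.
\]
In particular $G^{[1]}=\Gamma(G)$. On the open chain $J_1B_1J_2\cdots J_sB_sJ_{s+1}$, let $G_k$ be the copy of $G$ acting on $J_kB_kJ_{k+1}$. The product $G_sG_{s-1}\cdots G_1$ carries $x_{\alpha_k}y_{\alpha_{k-1}}$ on $J_k$ for $2\le k\le s$. It carries $x_{\alpha_1}$ on $J_1$ and $y_{\alpha_s}$ on $J_{s+1}$. So $G^{[s]}$ is the closure of this product with respect to $J_1$ and $J_{s+1}$, and~\eqref{eq:crude} gives $\|G^{[s]}\|\le(\dim J)^2\|G\|^s$. For an integer $q\ge1$ it follows that
\begin{equation}
Z_s:=\tr\big[(G^{[s]\dagger}G^{[s]})^q\big]\le(d^\ell\dim J)^s(\dim J)^{4q}\|G\|^{2qs}.
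\label{eq:Zs}
\end{equation}

\emph{Step 2: a transfer matrix.} Take $2q$ copies of $J$ and of $J'$, and a single $B$. Let $K_{(i)}$ and $G_{(i)}$ act on $B$ and on the $i$-th copies of $J$ and $J'$. Define
\[
\Pi=G_{(1)}^\dagger G_{(2)}G_{(3)}^\dagger\cdots G_{(2q)},\qquad\Omega=\tr_B\Pi.
\]
Let $R$ be the least number of terms in a decomposition $\Omega=\sum_{a=1}^R\xi_a\otimes\eta_a$, with $\xi_a$ acting on $J^{\otimes2q}$ and $\eta_a$ on $J'^{\otimes2q}$. Let $\theta$ be the bilinear form given on elementary tensors by
\[
\theta(y_1\otimes\dots\otimes y_{2q},\,x_1\otimes\dots\otimes x_{2q})
=\tr\big[(y_1x_1)(x_2y_2)(y_3x_3)\cdots(x_{2q}y_{2q})\big].
\]
Expand the trace in~\eqref{eq:Zs}. The trace over each $B_k$ produces a copy of $\Omega$. The trace over $J_k$ pairs, through $\theta$, the second factor of copy $k-1$ with the first factor of copy $k$, cyclically. Therefore
\[
Z_s=\tr T^s\quad\text{for all }s\ge1,\qquad T=\big(\theta(\eta_a,\xi_b)\big)_{a,b=1}^R.
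\]
By~\eqref{eq:Zs} and (C1), every eigenvalue of $T$ has modulus at most $d^\ell\dim J\,\|G\|^{2q}$. Consequently
\begin{equation}
\|\Gamma(G)\|^{2q}\le Z_1=\tr T\le R\,d^\ell\dim J\,\|G\|^{2q}.
\label{eq:trace}
\end{equation}

\emph{Step 3: the size of $T$.} The operator $\Pi$ is a product of $2q$ polynomials of degree at most $m$, the $i$-th being a polynomial in $K_{(i)}$. Replace each $h_j$ by $\zeta_jh_j$, where $\zeta_1,\dots,\zeta_r$ are scalar variables, and expand $\Pi(\zeta)=\sum_{\mathbf n}\zeta^{\mathbf n}\Pi_{\mathbf n}$. There are at most $(2qm+1)^r$ terms, each of total degree at most $2qm$. Fix $\mathbf n$ and choose $j$ with $n_j\le2qm/r$.

Across cut $j$ write
\[
K_{(i)}(\zeta)=K_{L,i}+\zeta_j\sum_{a=1}^{d^2}u_a\otimes u'_a+K_{R,i}.
\]
Here $K_{L,i}$ acts on the left and depends only on $\zeta_1,\dots,\zeta_{j-1}$, while $K_{R,i}$ acts on the right and depends only on $\zeta_{j+1},\dots,\zeta_r$. Every word in the expansion of $\Pi(\zeta)$ is a product across the cut. Its left factor is a concatenation of $2q$ words of length at most $m$, the $i$-th in the letters $K_{L,i},u_1,\dots,u_{d^2}$. In the coefficient of $\zeta_j^{n_j}$, exactly $n_j$ of these letters are $u$'s. A left factor is specified by the $2q$ lengths and by the positions and labels of the $u$'s. So the number of left factors is at most
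\[
(m+1)^{2q}\binom{2qm}{n_j}d^{2n_j}\le(m+1)^{2q}(erd^2)^{2qm/r}=\big((m+1)e^{\kappa m}\big)^{2q}.
\]
Group the words by their left factor, and extract the coefficients of the other variables separately on the two sides. This writes $\Pi_{\mathbf n}$ as a sum of at most that many products across cut $j$. The trace over $B$ maps each of them to a product between $J^{\otimes2q}$ and $J'^{\otimes2q}$. Summing over $\mathbf n$,
\[
R\le(2qm+1)^r\big((m+1)e^{\kappa m}\big)^{2q}.
\]
Insert this in~\eqref{eq:trace}, take $2q$-th roots, and let $q\to\infty$.
\end{IEEEproof}

\begin{remark}
Counting the words of a single polynomial, as in~\cite{aklv}, costs a factor exponential in $\ell$, because different terms use different cuts. In the proof above this factor is paid once for $2q$ polynomials, and it disappears in the limit. The longer rings are what make this amortization possible.
\end{remark}

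We now bound the closed evolution for complex times.

\begin{lemma}
\label{lem:complex}
Suppose that $0\preceq K\preceq W$, with $W>0$. Then, for $\RE z>0$,
\[
\|\Gamma(e^{-zK})\|\le2\ell^2\exp\Big(\frac{W\sinh^2(2\kappa)\,|z|^2}{4\RE z}\Big).
\]
\end{lemma}
\begin{IEEEproof}
Let $w=Wz/2=a+ib$, and expand $e^{-w(1-\cos\varphi)}=\sum_{m\in\mathbb Z}c_me^{im\varphi}$. Since $c_m=c_{-m}$,
\[
e^{-zK}=\sum_{m\in\mathbb Z}c_m\,T_{|m|}(1-2K/W),
\]
where $T_m$ is the Chebyshev polynomial of degree $m$. Each operator $T_{|m|}(1-2K/W)$ has norm at most $1$. For real $\varphi$ and $\eta$,
\[
\RE\big(w\cos(\varphi+i\eta)\big)\le\sqrt{a^2\cosh^2\eta+b^2\sinh^2\eta}
=\sqrt{a^2+|w|^2\sinh^2\eta}\le a+\frac{|w|^2\sinh^2\eta}{2a}.
\]
Shifting the contour in the Fourier integral by $\pm2\kappa i$ therefore gives
\[
|c_m|\le\exp\Big(-2\kappa|m|+\frac{W\sinh^2(2\kappa)\,|z|^2}{4\RE z}\Big).
\]
Apply Lemma~\ref{lem:poly} to each term. Since $1/\kappa\le r$, we have
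\[
\sum_{m\in\mathbb Z}(|m|+1)e^{-\kappa|m|}\le2(1-e^{-\kappa})^{-2}\le2(1+1/\kappa)^2\le2\ell^2,
\]
and the bound follows.
\end{IEEEproof}

For real times of order $\ell$, the closed evolution is almost unitary.

\begin{lemma}
\label{lem:real}
Let $c=\lfloor\ell/2\rfloor$ and $\tau=c/(4d^2)$. For real $t$ with $|t|\le\tau$,
\[
\|\Gamma(e^{itK})\|\le1+(t/\tau)^2.
\]
\end{lemma}
\begin{IEEEproof}
We treat $t\ge0$, the other case being identical. Across cut $c$ write $K=K_L+h_c+K_R$. Expanding in the matrix units of site $c$ gives $h_c=\sum_{\alpha=1}^{d^2}a_\alpha\otimes b_\alpha$, with all factors of norm at most $1$.

Fix $a=a_\alpha$. For $0\le k<c$, let $a^{(k)}(t)$ be the Heisenberg evolution of $a$ under $h_{c-k}+\dots+h_{c-1}$. It is supported on sites $c-k,\dots,c$. Let $a^{(c)}(t)$ be the evolution under $K_L$, and put $h_0=v$. Adding $X$ to the generator does not change $a^{(c-1)}$. So, for $1\le k\le c$, Duhamel's formula gives
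\[
\|a^{(k)}(t)-a^{(k-1)}(t)\|\le\int_0^t\|[h_{c-k},a^{(k-1)}(s)]\|\,ds.
\]
For $k=1$ the integrand is at most $2$. For $k\ge2$, the operator $h_{c-k}$ commutes with $a^{(k-2)}(s)$, so the integrand is at most $2\|a^{(k-1)}(s)-a^{(k-2)}(s)\|$. By induction,
\[
\|a^{(c)}(t)-a^{(c-1)}(t)\|\le(2t)^c/c!\le(2et/c)^c.
\]
The same bound holds for $b_\alpha$ on the right, where there are $\ell-c\ge c$ sites, because $2t\le c$.

Let $g(t)$ be the evolution of $h_c$ under $K_L+K_R$, and let $\hat g(t)$ be its evolution under $D-h_c$. We have shown that
\[
\|g(t)\|_\pi,\ \|\hat g(t)\|_\pi\le d^2,\qquad\|g(t)-\hat g(t)\|_\pi\le2d^2(2et/c)^c.
\]
The operator $U(t)=e^{itK}e^{-it(K_L+K_R)}$ solves $U'=iUg$ with $U(0)=1$. Let $\hat U$ solve the same equation with $\hat g$. It is a unitary acting on $B$ only. Comparing the two Dyson series and using $d\ge2$,
\[
\|U(t)-\hat U(t)\|_\pi\le2d^2t\,e^{d^2t}\Big(\frac{2et}{c}\Big)^c
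\le\Big(\frac t\tau\Big)^{c+1}\frac c2\Big(\frac{e^{5/4}}{8}\Big)^c\le\Big(\frac t\tau\Big)^2.
\]
Finally,
\[
e^{itK}=\hat U\,(e^{itK_L}\otimes e^{itK_R})+(U-\hat U)(e^{itK_L}\otimes e^{itK_R}).
\]
The closure of the first term is a product of three unitaries. By~\eqref{eq:proj}, the closure of the second has norm at most $(t/\tau)^2$.
\end{IEEEproof}

Lemma~\ref{lem:complex} needs a bound on the spectral width, whereas $X$ and $Y$ are arbitrary. The next lemma removes this obstacle.

\begin{lemma}
\label{lem:trunc}
There are $\tilde X\preceq X$ and $\tilde Y\preceq Y$ such that $\tilde K=\tilde X+v+D+v'+\tilde Y$ satisfies
\[
E(\tilde K)\ge E(K)-2/\ell,\qquad \tilde K\preceq E(\tilde K)+7\ell.
\]
\end{lemma}
\begin{IEEEproof}
Write $K=X+v+Z$, where $Z$ acts on $B\otimes J'$. Shift $X$ and $Z$ so that $E(X)=E(Z)=0$. A product state shows that $E(K)\le1$. Let $\tilde X=\min(X,\ell+2)$, and let $Q$ be the spectral projector of $X$ on $[\ell+2,\infty)$. It commutes with $\tilde X$ and $Z$. For a unit vector $\phi$ with $\|Q\phi\|=y$,
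\[
\langle\phi,(\tilde X+v+Z)\phi\rangle\ge E(K)(1-y^2)+(\ell+1)y^2-2y\ge E(K)+\ell y^2-2y\ge E(K)-1/\ell.
\]
Now truncate $Y$ in the same way. The spectral width of the resulting operator is at most $2(\ell+2)+2(\ell+1)\le7\ell$.
\end{IEEEproof}

We can now compare the chain with the ring.

\begin{proposition}
\label{prop:ring}
Every wire Hamiltonian with $J'$ a copy of $J$ satisfies $E(\Gamma(K))\ge E(K)-\delta_\ell$.
\end{proposition}
\begin{IEEEproof}
With $E_0=E(X)+E(D)+E(Y)$ we have $E(K)\le E_0+2$ and $E(\Gamma(K))\ge E_0-2$. So the loss is at most $4$. Since $\kappa\le2L/\ell$, the case $\kappa>1/2$ gives $\delta_\ell>20L>4$, and there is nothing to prove. Assume $\kappa\le1/2$.

Replace $K$ by $\tilde K$ from Lemma~\ref{lem:trunc}. This costs $2/\ell$, and $\Gamma(\tilde K)\preceq\Gamma(K)$. After a shift we may assume that $E(K)=0$ and $K\preceq W=7\ell$. Let $\psi$ be a unit ground vector of $\Gamma(K)$. The entire function
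\[
f(z)=\langle\psi,\Gamma(e^{-zK})\psi\rangle
\]
satisfies $f(0)=1$ and $f'(0)=-E(\Gamma(K))$. Define
\[
C=\log(2\ell^2)+1+\tfrac14W\tau\sinh^2(2\kappa),\qquad
F(z)=f(z)\exp\Big(\frac{z^2}{\tau^2}-\frac{2C\tau z}{\tau^2+z^2}\Big).
\]
The function
\[
\frac{2\tau z}{\tau^2+z^2}=\frac{\tau}{z+i\tau}+\frac{\tau}{z-i\tau}
\]
has nonnegative real part for $\RE z\ge0$. Hence $F$ is bounded and analytic on the half-disc $\{|z|<\tau,\ \RE z>0\}$. It is continuous up to the boundary, except at $\pm i\tau$.

For $z=it$ with $|t|<\tau$, Lemma~\ref{lem:real} gives
\[
|F(z)|\le(1+t^2/\tau^2)\,e^{-t^2/\tau^2}\le1.
\]
For $z=\tau e^{i\varphi}$ with $|\varphi|<\pi/2$, we have $2\tau z/(\tau^2+z^2)=1/\cos\varphi$. Lemma~\ref{lem:complex} then gives
\[
\log|F(z)|\le\log(2\ell^2)+\frac{W\tau\sin\!\mathrm{h}^2(2\kappa)}{4\cos\varphi}+1-\frac{C}{\cos\varphi}\le0.
\]
By (C2), $|F|\le1$ on the half-disc. Since $F(0)=1$, the real number $F'(0)=-E(\Gamma(K))-2C/\tau$ is nonpositive. Thus $E(\Gamma(K))\ge-2C/\tau$.

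It remains to collect the constants. We have $\tau\ge\ell/(12d^2)$, $\log(2\ell^2)+1\le2L$, and $\sinh(2\kappa)\le2.36\,\kappa\le4.72\,L/\ell$. Therefore
\[
\frac2\ell+\frac{2C}\tau\le\frac{2+48d^2L+78L^2}{\ell}\le\delta_\ell,
\]
as claimed.
\end{IEEEproof}

We return to the local copies and treat the case of two agents.

\begin{lemma}
\label{lem:two}
Let $K=X+v+D+v'+Y$ be a wire Hamiltonian on $A\otimes B\otimes A'$, where $A$ and $A'$ are arbitrary systems. If $\mu$ is a state on $AB$, $\nu$ is a state on $BA'$, and $\mu_B=\nu_B$, then
\begin{equation}
\tr\big((X+v+D)\mu\big)+\tr\big((v'+Y)\nu\big)\ge E(K)-\delta_\ell.
\label{eq:two}
\end{equation}
Consequently, there is a Hermitian operator $\lambda$ on $B$ such that
\[
E(X+v+D+\lambda)+E(v'+Y-\lambda)\ge E(K)-\delta_\ell.
\]
\end{lemma}
\begin{IEEEproof}
Let $J$ have dimension $(\dim A\,\dim B\,\dim A')^2$. Choose a factorization $J\cong A\otimes V$ and a purification $\psi\in J\otimes B$ of $\mu$. Choose also a factorization $J\cong A'\otimes V'$ and a purification $\psi'\in J\otimes B$ of $\nu$. The two vectors have the same marginal on $B$, so by (B1) they differ by a unitary on $J$. Absorbing this unitary into the second factorization, we may assume $\psi'=\psi$.

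Let $X$ and $v$ act on $J$ through the first factorization. Let $v'$ and $Y$ act on a copy $J'$ through the second. The resulting wire Hamiltonian is $\bar K=K\otimes1_{VV'}$, so $E(\bar K)=E(K)$. The left-hand side of~\eqref{eq:two} equals $\langle\psi,\Gamma(\bar K)\psi\rangle$, and~\eqref{eq:two} follows from Proposition~\ref{prop:ring}. The last assertion follows from Lemma~\ref{lem:duality} with two agents.
\end{IEEEproof}

The main theorem follows by choosing the transfers one at a time.

\begin{theorem}
\label{thm:main}
For every chain as in Section~\ref{sec:setup} and every $\ell\ge2$,
\[
0\le E^\star-E_\ell\le(N-1)\,\delta_\ell\le M\,\frac{50\,d^2L+80L^2}{\ell^2}.
\]
In particular, the lower bounds $\sum_i\rho^i(t)$ produced by DBEC converge to a value within $(N-1)\delta_\ell$ of $E^\star$.
\end{theorem}
\begin{IEEEproof}
Given $\lambda^{i-1}$, define on $B_{i-1}\cdots B_N$ the operator
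\[
K^i=-\lambda^{i-1}+H^i+\dots+H^N.
\]
Thus $K^1=H$. For $i<N$, the operator $K^i$ is a wire Hamiltonian with $A=B_{i-1}$, $B=B_i$ and $A'=B_{i+1}\cdots B_N$. Indeed, the previous transfer is part of the term $X$, on which Definition~\ref{def:wire} places no restriction. Lemma~\ref{lem:two} provides $\lambda^i$ such that
\[
E(H^i+\lambda^i-\lambda^{i-1})+E(K^{i+1})\ge E(K^i)-\delta_\ell.
\]
The first term is $\rho^i$, and $E(K^N)=\rho^N$. Summing over $i<N$ gives $\sum_i\rho^i\ge E^\star-(N-1)\delta_\ell$. Lemma~\ref{lem:duality} completes the proof.
\end{IEEEproof}

For translation-invariant chains, let $E^{\rm ring}(n)$ be the ground energy on a ring of $n$ sites. Removing one bond shows that $E^{\rm ring}(n)/n\to e_\infty$.

\begin{corollary}
\label{cor:lti}
For every $h$ with $\|h\|\le1$, every $n\ge4$ and $\ell=\lfloor n/2\rfloor$,
\[
0\le e_\infty-e_n\le\frac{\delta_\ell}{\ell}=O\Big(\frac{d^2\log^2n}{n^2}\Big).
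\]
Moreover, $E^{\rm ring}(n)\ge n\,e_\infty-O(d^2\log^2n/n)$.
\end{corollary}
\begin{IEEEproof}
Average a ground state of a ring of $n'\ge n$ sites over translations, and restrict it to $n$ consecutive sites. The result is feasible for~\eqref{eq:lti}, so
\begin{equation}
e_n\le E^{\rm ring}(n')/n'\qquad(n'\ge n).
\label{eq:ringlti}
\end{equation}
Letting $n'\to\infty$ gives $e_n\le e_\infty$.

Conversely, let $\mu$ be optimal for~\eqref{eq:lti}. Its marginals on intervals of equal length coincide. For $M=(N+1)\ell$, assign to every agent the marginal of $\mu$ on $2\ell$ consecutive sites. This is feasible for~\eqref{eq:copies} and has cost $(M-1)e_n$. By Theorem~\ref{thm:main}, $E^\star-(M-1)e_n\le M\delta_\ell/\ell$. Divide by $M$ and let $N\to\infty$. The last claim follows from~\eqref{eq:ringlti} with $n'=n$.
\end{IEEEproof}

\begin{corollary}
\label{cor:alg}
Fix $d$. Given $\varepsilon\in(0,1/2]$ and the entries of the $h_j$ to $O(\log(1/\varepsilon))$ bits, a deterministic classical algorithm computes $E^\star$ within $\varepsilon M$ using
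\[
M\cdot2^{O(\varepsilon^{-1/2}\log(1/\varepsilon))}
\]
arithmetic operations. In particular, additive error $1$ is attained in time $2^{O(\sqrt M\log M)}$.
\end{corollary}
\begin{IEEEproof}
Round the entries and rescale slightly, so that the norms stay at most $1$ and each bond changes by at most $\varepsilon/4$. Then delete every $\lceil4/\varepsilon\rceil$-th bond. Together these steps change $E^\star$ by at most $\varepsilon M/2$, and they leave independent segments of length $O(1/\varepsilon)$.

Choose $\ell=O(\varepsilon^{-1/2}\log(1/\varepsilon))$ with $\delta_\ell/\ell\le\varepsilon/4$, and solve~\eqref{eq:copies} on each segment to accuracy $\varepsilon/4$. This is a semidefinite program with $O(1/\varepsilon)$ matrices of order $d^{2\ell}$. Its feasible set is bounded and contains, within its affine hull, the ball of radius $d^{-2\ell}$ about the maximally mixed states. So the ellipsoid method~\cite{gls} solves it in time $d^{O(\ell)}$. By Theorem~\ref{thm:main}, the sum of the computed values has error at most $\varepsilon M$.
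\end{IEEEproof}

We conclude the analysis with primal recovery. Since the local copies may have no common extension, we build a global state by channels, that is, completely positive trace-preserving maps. We write $\Phi^*$ for the adjoint of a channel $\Phi$.

\begin{lemma}
\label{lem:channel}
Let $K=v+D+v'+Y$ be a wire Hamiltonian on $S\otimes B\otimes A'$, with $X=0$. There is a channel $\Phi$ from $B$ to $BA'$ such that
\[
(\id_S\otimes\Phi^*)(K)\otimes1_{A'}\preceq K+\delta_\ell.
\]
\end{lemma}
\begin{IEEEproof}
Fix a state $\sigma$ on $SBA'$. Let $\mu$ be a pure state on $AB$, where $A=S\otimes V$, such that $\mu_{SB}=\sigma_{SB}$. For any Hermitian $X$ on $A$, apply~\eqref{eq:two} to $\mu$ and $\nu=\sigma_{BA'}$. This gives
\[
\min_{\omega}\ \big[\tr(K\omega)+\tr\big(X(\omega_A-\mu_A)\big)\big]\le\tr(K\sigma)+\delta_\ell,
\]
where $\omega$ ranges over the states on $ABA'$. Take the supremum over $X$ and use (A1). We obtain a state $\omega$ with $\omega_A=\mu_A$ and $\tr(K\omega)\le\tr(K\sigma)+\delta_\ell$. By (B2), $\omega=(\id\otimes\Phi)(\mu)$ for some channel $\Phi$. Hence
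\[
\max_\sigma\min_\Phi\ \tr\Big[\big((\id_S\otimes\Phi^*)(K)\otimes1_{A'}-K\big)\sigma\Big]\le\delta_\ell.
\]
The objective is affine in each argument, so by (A1) a single $\Phi$ works for all $\sigma$.
\end{IEEEproof}

\begin{theorem}
\label{thm:primal}
For every chain and every $\ell\ge2$, there is a matrix product state of bond dimension at most $d^{2\ell}$ with energy at most $E^\star+(N-1)\delta_\ell$. For fixed $d$, bond dimension $2^{O(\varepsilon^{-1/2}\log(1/\varepsilon))}$ therefore suffices for energy at most $E^\star+\varepsilon M$.
\end{theorem}
\begin{IEEEproof}
Set $w^N=v^N$ and $Y^N=D^N$. For $i=N-1,\dots,1$, apply Lemma~\ref{lem:channel} to $v^i+D^i+w^{i+1}+Y^{i+1}$, with $S$ the last site of $B_{i-1}$, $B=B_i$ and $A'=B_{i+1}$. Call the channel $\Phi_i$, and define
\[
w^i=\Phi_i^*(v^i),\qquad Y^i=\Phi_i^*(D^i+w^{i+1}+Y^{i+1}).
\]
The operator $w^i$ acts on $S$ and $B_i$ and has norm at most $1$, and $Y^i$ acts on $B_i$. So the recursion can continue. Summing the inequalities of the lemma gives
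\[
D^0+w^1+Y^1\preceq H+(N-1)\delta_\ell.
\]
Prepare a pure ground state of $D^0+w^1+Y^1$ on $B_0B_1$, and apply $\Phi_1,\dots,\Phi_{N-1}$ in this order. By construction, the energy of the output is $E(D^0+w^1+Y^1)\le E^\star+(N-1)\delta_\ell$.

Expanding the channels in Kraus operators writes the output as a mixture of pure states. In each of them, everything to the right of $B_i$ is obtained from $B_{i+1}$ by linear maps. So the Schmidt rank is at most $d^\ell$ between blocks, and at most $d^{2\ell}$ across any cut. One of these pure states has energy at most the average.
\end{IEEEproof}

\section{An Exactly Solvable Example}
\label{sec:example}

In this section we show that the exponent in Corollary~\ref{cor:lti} is optimal. Consider the XX chain, with $d=2$ and
\[
h=-\big(|01\rangle\langle10|+|10\rangle\langle01|\big),\qquad\|h\|=1.
\]
By the Jordan--Wigner solution~\cite{lsm}, the lowest energy with $k$ particles on a ring of $n'$ sites is $-2\sin(\pi k/n')/\sin(\pi/n')$. For even $n'\ge4$ this gives
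\[
E^{\rm ring}(n')=-\frac{2}{\sin(\pi/n')},\qquad e_\infty=-\frac2\pi.
\]
Given $n\ge4$, let $n'\in\{n,n+1\}$ be even. We use~\eqref{eq:ringlti} and the inequality $x/\sin x\ge1+x^2/6$ on $(0,\pi)$, and find
\[
e_\infty-e_n\ge\frac2\pi\Big(\frac{\pi/n'}{\sin(\pi/n')}-1\Big)\ge\frac{\pi}{3(n+1)^2}.
\]
The example embeds in any dimension $d\ge2$ by tensoring each site with nothing but idle levels on which $h$ vanishes. Such levels only cut the chain into open XX segments, which does not lower $e_\infty$. Combining with Corollary~\ref{cor:lti}, for every fixed $d\ge2$ and all $n\ge4$,
\[
\frac{\pi}{3(n+1)^2}\le\sup_{\|h\|\le1}(e_\infty-e_n)\le O\Big(\frac{\log^2n}{n^2}\Big).
\]

\section{Conclusions}

We have determined the worst-case convergence exponent of the marginal relaxation for quantum spin chains. Optimized transfers between windows improve the error of Anderson's bound from $1/n$ to $1/n^2$, up to a factor $\log^2n$, without any assumption on the low-energy spectrum. This gives an algorithm for the ground energy per site, and a matrix product approximation, whose cost is exponential in $\varepsilon^{-1/2}\log(1/\varepsilon)$. We do not know whether the logarithmic factor is necessary. Our lower bound concerns the relaxation only, and it does not exclude faster algorithms of a different kind.

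\appendix

\subsection{Optimization and Duality}

We use three standard facts; see~\cite{rockafellar} for the first two and~\cite[Proposition~3.2.6]{bertsekas} for the third.

\emph{(A1)} Let $\mathcal X$ and $\mathcal Y$ be nonempty closed convex sets in finite dimension, with $\mathcal X$ compact. If $\phi$ is affine in each argument, then $\min_{\mathcal X}\sup_{\mathcal Y}\phi=\sup_{\mathcal Y}\min_{\mathcal X}\phi$.

\emph{(A2)} Consider the minimization of a linear function over a compact convex set, subject to affine equations. If some feasible point lies in the relative interior of the set, then the Lagrangian dual with respect to the equations has the same value and attains it.

\emph{(A3)} Suppose that a concave function on $\mathbb R^k$ attains its maximum. Consider the supergradient method with bounded supergradients and positive steps satisfying $\sum\gamma(t)=\infty$ and $\sum\gamma(t)^2<\infty$. Then the iterates converge to a maximizer.

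\subsection{Purifications}

The following facts can be found in~\cite{watrous}.

\emph{(B1)} Two unit vectors in $J\otimes B$ with the same marginal on $B$ differ by a unitary on $J$.

\emph{(B2)} Let $\mu$ be a pure state on $AB$, and let $\omega$ be a state on $AB'$ with $\omega_A=\mu_A$. Then $\omega=(\id_A\otimes\Phi)(\mu)$ for some channel $\Phi$ from $B$ to $B'$.

\subsection{Complex Analysis}

\emph{(C1)} The spectral radius of a complex matrix $T$ equals $\limsup_{s\to\infty}|\tr T^s|^{1/s}$. Indeed, $\sum_{s\ge1}z^s\tr T^s$ is a rational function with a pole at the reciprocal of each nonzero eigenvalue, and no other poles.

\emph{(C2)} (Lindel\"of's maximum principle.) Let $F$ be bounded and analytic on a bounded plane domain. If $\limsup|F|\le1$ at all but finitely many boundary points, then $|F|\le1$ on the domain.

\end{document}
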